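\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Depth of free-by-cyclic groups is a quasi-isometry invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Mutanguha's conjecture that free group automorphisms with quasi-isometric mapping tori have the same lamination depth. The mapping tori are arbitrary; in particular, they need not be hyperbolic. The proof attaches to a free-by-cyclic group affine actions on Hilbert space that are natural under quasi-isometric embeddings, and whose point stabilizers distinguish nested laminations from maximal ones. Along the way, we prove a rank inequality of Gaboriau--Levitt type for affine actions of free groups with tempered linear part.
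\end{abstract}

\section{Introduction}

Let $F$ be a finitely generated nontrivial free group and $\phi=[\Phi]\in\Out(F)$. The mapping torus
\[M(\phi)=\langle F,t\mid tgt^{-1}=\Phi(g)\text{ for all }g\in F\rangle\]
is a \emph{free-by-cyclic} group. One such group may have many monodromies, and a quasi-isometry need not respect any of the corresponding fibrations. The basic problem is to decide how much of the dynamics of $\phi$ survives in the large-scale geometry of $M(\phi)$.

Two answers are well known. The group is hyperbolic exactly when $\phi$ is atoroidal \cite{Bri}. Polynomial growth of $\phi$, together with its degree, is also visible geometrically \cite{Mac,Mut}. When $\phi$ grows exponentially, its dynamics are organized by a finite set of attracting laminations \cite{BFH}. These can be nested in one another, and the \emph{depth} $\delta(\phi)$ is the size of the largest chain. Mutanguha conjectured that depth is a quasi-isometry invariant of $M(\phi)$ \cite[Conjecture~5.5]{Mut}. Depth zero is the case of polynomial growth.

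The closest earlier result is due to Dowdall, Guerch, Gupta, Mutanguha and Uyanik \cite{DGGMU}. They characterize certain subgroups of $M(\phi)$ algebraically and deduce that depth is a commensurability invariant. Quasi-isometries are much more flexible than commensurations: Nguyen recently found groups that are quasi-isometric to free-by-cyclic groups, with polynomial or exponential monodromy, but are not even virtually free-by-cyclic \cite{Ngu}. We prove the conjecture in full.

\begin{main}\label{A}
Let $F,F'$ be finitely generated nontrivial free groups, $\phi\in\Out(F)$ and $\psi\in\Out(F')$. If $M(\phi)$ and $M(\psi)$ are quasi-isometric, then $\delta(\phi)=\delta(\psi)$.
\end{main}

The same argument gives an obstruction to embeddings.

\begin{main}\label{B}
If $M(\psi)$ quasi-isometrically embeds in $M(\phi)$ and $M(\phi)$ is hyperbolic, then $\delta(\psi)\le\delta(\phi)$.
\end{main}

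One ingredient concerns free groups alone. An affine isometric action on a Hilbert space is \emph{tempered} if its linear part is weakly contained in the regular representation. The next statement parallels the Gaboriau--Levitt inequality for actions on $\RR$-trees \cite{GL95}.

\begin{main}\label{C}
Consider a tempered affine action of $F$. If points $p_1,\dots,p_m$ lie in distinct orbits and have nontrivial stabilizers $F_1,\dots,F_m$, then
\[\sum_i(\rk F_i-1)\le\rk F-1.\]
In particular, all point stabilizers are finitely generated.
\end{main}

\subsection{Comparison with 3-manifolds}

For a surface homeomorphism, the laminations correspond to the hyperbolic pieces of the mapping torus. Kapovich and Leeb showed that quasi-isometries preserve these pieces by recognizing the flats that separate them \cite{KL}. Nested laminations have no counterpart in that setting, and flats cannot detect them. The groups for which Theorem~\ref{A} is hardest are those with no splitting over $\ZZ$ or $\ZZ^2$. We therefore use separation arguments only to reduce to such groups, and recognize nesting analytically.

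\subsection{Sketch of key ideas}

Suppose a group of depth $d$ is mapped into a group $S$. We want to show that a subgroup of depth $d-1$ lands near a subgroup of $S$ whose depth is less than that of $S$.

Free-by-cyclic groups have no $\ell^2$-cohomology. Deleting each $2$-cell independently with probability $\epsilon$ creates first cohomology of von Neumann dimension proportional to $\epsilon$. After dividing by $\epsilon$ and letting $\epsilon\to0$, we obtain a tempered affine action, which we call a \emph{resistance action} (\S\ref{sec:res}). Independent percolation can be transported by a quasi-isometric embedding, and the normalization is the same for every group. As a result, a subgroup with a fixed point is mapped to a set that is bounded in the resistance action of the target.

In the absence of splittings, resistance actions see exactly the top of the poset of laminations. A nested lamination is always carried by a point stabilizer (\S\ref{sec:nested}). For a suitable choice of deleted cells, a maximal lamination is not (\S\ref{sec:maximal}).

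It remains to turn a bounded set in the target, which has no symmetry at all, into a subgroup. An entropy argument shows that a random walk along the set keeps returning to a coset of a point stabilizer, and Theorem~\ref{C} shows that this stabilizer is free-by-cyclic (\S\ref{sec:tempered}). The induction is carried out in \S\ref{sec:main}. Train track lemmas are proved in Appendix~\ref{app:tt}, and the reduction to groups without splittings in Appendix~\ref{app:sep}.

Several of the tools have precedents. Dimension counts for invariant percolation go back to Gaboriau and Lyons \cite{Gab,Lyo}. Rescaled limits of cocycles, and their transport along quasi-isometries, appear in the work of Shalom \cite{Sha00,Sha04}. Subgroups and subsets on which cohomology classes vanish were studied by Peterson--Thom \cite{PT} and Bourdon--Kleiner \cite{BK}. Our proof of Theorem~\ref{C} establishes a form of the $L^2$-independence of Antol\'in and Jaikin-Zapirain \cite{AJ}. Lemma~\ref{lem:axiom} is an exact version of the projection axiom of \cite{BBF}.

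\subsubsection*{Further directions}
We do not know whether Theorem~\ref{B} holds for non-hyperbolic targets. The only step that uses more than an embedding is the torus case of Lemma~\ref{lem:elliptic}. We also leave open the quasi-isometry invariance of the depth spectrum of \cite{DGGMU}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G=F\rtimes_\Phi\ZZ$. Groups carry word metrics, and $N_r$ denotes the $r$-neighborhood. A set is \emph{near} another if it lies in some neighborhood of it. Generating sets are chosen to contain generators of the subgroups under discussion; in particular, the Cayley tree of $F$ is a subgraph of the Cayley graph of $G$. The trivial group counts as cyclic. The constant $C$ may change from line to line.

\subsection{Subtori and splittings}

A \emph{subtorus} of $G$ is a subgroup $K\not\le F$ whose \emph{fiber} $K\cap F$ is nontrivial and finitely generated. It is free-by-cyclic, with monodromy induced by conjugation, and it is undistorted \cite{Mut}. Its \emph{rank} is the rank of its fiber. A \emph{torus} is a subtorus of rank one. Every amenable subgroup of $G$ is cyclic or a torus; we call these subgroups \emph{slender}.

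A \emph{splitting} is a minimal nontrivial action on a simplicial tree. It is \emph{cyclic} or \emph{slender} if its edge groups are. It is \emph{relative} to a family of subgroups if they are elliptic. When $F$ is not cyclic, slender splittings of $G$ are the same as $\phi$-invariant cyclic splittings of $F$, and cyclic splittings of $G$ are the same as $\phi$-invariant free splittings of $F$ \cite[Lemma~3.1]{Mut}. No edge group lies in $F$. The noncyclic vertex groups are subtori of rank at most $\rk F$, and of strictly smaller rank if the splitting is cyclic.

We call $G$ \emph{polynomial} if $\delta(\phi)=0$. A polynomial group has a cyclic splitting \cite[Theorem~3.2]{Mut}. The family $\mathcal P(G)$ of maximal polynomial subtori is finite up to conjugacy, and every torus lies in one of its members \cite[Proposition~3.6]{Mut}.

\subsection{Attracting laminations}

A \emph{line} is a bi-infinite geodesic in the Cayley tree of $F$. The group $G$ acts on $\partial F$, and hence on lines, through its conjugation action on $F$. A \emph{generic leaf} is a line that is generic in the sense of \cite[Definition~3.1.5]{BFH}. It is birecurrent and not periodic, and the closure of its $F$-orbit is an attracting lamination $\Lambda$. We write $[\Lambda]$ for the $\phi$-orbit of $\Lambda$. The \emph{height} of the leaf is the size of the largest chain of attracting laminations with top $\Lambda$. Thus $\delta(G):=\delta(\phi)$ is the largest height.

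A finitely generated subgroup of $F$ \emph{carries} the lines in its minimal subtree. It carries $\Lambda$ if it carries a generic leaf of $\Lambda$; it then carries a translate of every leaf of $\Lambda$. A subtorus carries whatever its fiber does. If two finitely generated subgroups carry the same generic leaf, then so does their intersection, which is therefore not cyclic.

\begin{lem}\label{lem:height}
The generic leaves of a subtorus $K$ are the generic leaves of $G$ carried by $K$, and their heights in $K$ and in $G$ agree.
\end{lem}

\begin{proof}
By M.~Hall's theorem, the fiber of $K$ is a free factor of a finite index subgroup of $F$. Some element of $K\setminus F$ normalizes both. For an invariant free factor, the claim follows from the train track description of generic leaves \cite[\S3.1]{BFH}. For powers and finite index subgroups, it follows from \cite[Proposition~2.17]{DGGMU} and its proof. Indeed, the covering map between the spaces of lines is closed, so chains lift below any given lamination.
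\end{proof}

Let $\mathcal N[\Lambda]$ be the nonattracting subgroup system of $[\Lambda]$, and let $\mathcal M[\Lambda]$ be the family of normalizers in $G$ of its members. We use the following facts from \cite[Theorem~3.1, Corollary~3.3, Lemmas~2.12, 3.4 and~3.5]{DGGMU}.
\begin{itemize}
\item[(N1)] $\mathcal M[\Lambda]$ is a malnormal family of proper subtori, finite up to conjugacy. Every polynomial subtorus lies in a member.
\item[(N2)] Some member carries $\Lambda'$ if and only if $[\Lambda]\not\subseteq[\Lambda']$. Moreover, $\mathcal N[\Lambda']$ supports $\mathcal N[\Lambda]$ if and only if $[\Lambda]\subseteq[\Lambda']$.
\item[(N3)] A subtorus that carries no lamination in $[\Lambda]$ lies in a member.
\end{itemize}
For (N3), note that no element of the fiber is weakly attracted to $[\Lambda]$. So the fiber lies in a member of $\mathcal N[\Lambda]$, which the subtorus normalizes by malnormality.

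Every attracting lamination has a \emph{pinned leaf} $(\ell,s,I)$. Here $\ell$ is a generic leaf, $s\in G\setminus F$ fixes both its ends, and $I\subset\ell$ is a finite segment such that $s^n\ell_1\to\ell$ for every line $\ell_1\supset I$. To find one, take the leaf through a periodic point in the interior of an edge of the corresponding stratum \cite[Lemma~3.1.9]{BFH} and apply bounded cancellation. The next three statements are proved in Appendix~\ref{app:tt}.

\begin{lem}\label{lem:nocross}
Let $W\le G$ be a subgroup with $W\cap F$ finitely generated, and let $\ell$ be a generic leaf of a lamination that $W\cap F$ does not carry. For every $r$, the two ends of $\ell$ lie in the same component of $G\setminus N_r(W)$.
\end{lem}

\begin{lem}\label{lem:label}
Let $(\ell,s,I)$ be a pinned leaf, and let a subtorus containing $s$ act on a set. Suppose that its fiber has finitely many orbits, that the stabilizers $F_x$ in the fiber are finitely generated, and that $F_x\cap F_y$ is cyclic for $x\ne y$. If $F_x$ carries $\ell$, then $sx=x$, and no other $F_y$ carries a line containing $I$.
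\end{lem}

\begin{prop}\label{prop:core}
Every attracting lamination is carried by a subtorus with no slender splitting.
\end{prop}

\subsection{Relative hyperbolicity}

If $G$ is not polynomial, then it is hyperbolic relative to $\mathcal P(G)$ \cite{GaL,Gho,DL}. Undistorted subgroups are relatively quasiconvex \cite{Hru}, and a malnormal relatively quasiconvex extension of a peripheral structure is again a peripheral structure \cite{Yan}. By (N1), $G$ is therefore hyperbolic relative to $\mathcal M[\Lambda]$. Let $\pr_A$ be a closest point projection to a peripheral coset $A$ for this structure. It has the following standard properties \cite{Sis}.
\begin{itemize}
\item[(R1)] The map $\pr_A$ is coarsely Lipschitz. A geodesic from $o\in A$ to $x$ projects into a ball about $o$ whose radius is bounded in terms of $d(o,\pr_Ax)$.
\item[(R2)] For $A'\neq A$, the set $\pr_A(A')$ is uniformly bounded. If $\pr_Ax$ is far enough from it, then $\pr_{A'}x$ is uniformly close to $\pr_{A'}(A)$.
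\end{itemize}
For $\theta\in(0,1)$, the \emph{Floyd metric} $\rho_o$ is the path metric in which an edge $e$ has length $\theta^{d(o,e)}$.
\begin{itemize}
\item[(R3)] There are $\theta$, $c>0$ and $D_0$ such that $\rho_o(x,y)\ge c$ whenever $o=\pr_Ax$ and $d(o,\pr_Ay)\ge D_0$.
\end{itemize}
Indeed, for some $\theta$ the Floyd completion maps continuously onto the Bowditch compactification \cite{Ger}. A sequence converges to the parabolic point of $A$ exactly when its projections to $A$ leave every bounded set. Translating $o$ to the identity and using compactness gives (R3).

\subsection{Tempered representations and $\ell^2$-cohomology}

A unitary representation $\pi$ is tempered if $\norm{\pi(f)}\le\norm{\lambda(f)}$ for all finitely supported $f$, where $\lambda$ is the regular representation. Temperedness passes to subgroups, subrepresentations, direct sums and ultraproducts, and to tensor products with arbitrary representations. In a tempered affine action, a nonamenable subgroup has at most one fixed point. We write $b(g)=g\cdot0$ for the orbit map.

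Free-by-cyclic groups have the \emph{rapid decay property} \cite[Corollary~1.2]{GaL} (see also \cite{Jol,DSa}). That is, for some $k$,
\[\norm{\lambda(f)}\le C\norm f_k,\qquad\text{where }\norm f_k^2=\sum_g(1+|g|)^{2k}|f(g)|^2.\]
For a tempered representation of a free group, Haagerup's inequality \cite{Haa} gives
\begin{equation}\label{eq:haa}
\sum_{|g|=r}|\langle\pi(g)v,w\rangle|^2\le(r+1)^2\norm v^2\norm w^2.
\end{equation}

The \emph{energy} of a function on a set of edges is the sum of the squares of its increments along them. All $\ell^2$-Betti numbers of $G$ vanish \cite[Theorem~1.39]{Luc}. When $G$ is nonamenable, this has the following consequence.
\begin{itemize}
\item[(D)] A Hilbert space valued function of finite energy on $G$ is the sum of a constant and a square-summable function.
\end{itemize}

\section{Tempered affine actions}\label{sec:tempered}

\subsection{Point stabilizers}

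\begin{proof}[Proof of Theorem~\ref{C}]
Let $T$ be the Cayley tree of $F$. Choose a nontrivial finitely generated free factor $K_i$ of each $F_i$, with minimal subtree $T_i\subset T$. It suffices to prove the inequality for the ranks of the $K_i$. To each coset $gK_i$ associate a \emph{sheet} $\Sigma$, which is a copy of $gT_i$ with the \emph{label} $p_\Sigma=gp_i$. Boundedly many sheets pass through each vertex.

Consider the square-summable families $a=(a_\Sigma)$ in which $a_\Sigma$ is a $1$-cycle on $\Sigma$. They form a Hilbert $F$-module of dimension $\sum_i(\rk K_i-1)$. The map $J(a)=\sum_\Sigma a_\Sigma$ sends it to the module of $\ell^2$-cycles on $T$, which has dimension $\rk F-1$. So it is enough to show that $J$ is injective. Suppose that it is not.

\emph{Step 1: some nonzero $a\in\ker J$ decays exponentially.} The kernel is defined by finitely many linear conditions at each vertex and each edge of $T$. For an oriented edge $e$, let $U_e$ be the finite-dimensional space of values $(a_\Sigma(e))$ that extend to a square-summable solution on the half-tree beginning with $e$. Let $Q_e(v)$ be the least squared norm of an extension of $v\in U_e$. There are finitely many orbits of edges, so $Q_e(v)\le C|v|^2$. If $v_{e'}$ are the values of the minimal extension on the edges following $e$, then
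\[\sum_{e'}Q_{e'}(v_{e'})=Q_e(v)-|v|^2\le(1-1/C)\,Q_e(v).\]
Hence the norm of a minimal extension on the sphere of radius $r$ decays exponentially in $r$. Now take a nonzero element of $\ker J$ and replace it by minimal extensions outside a large ball.

\emph{Step 2: we may assume that $a$ is supported on sheets with a single label.} Let $\chi(v)=\chi_0(\langle v,w\rangle)$, where $w$ is a vector and $\chi_0$ is a bounded Lipschitz function. We claim that $(\chi(p_\Sigma)a_\Sigma)$ lies in $\ker J$. Fix an oriented edge $e$. Let $E_r$ be the set of edges at distance $r$ beyond $e$, oriented away from $e$, and write $x'$ for the initial vertex of $e'\in E_r$. Since $a_\Sigma$ is a cycle, $a_\Sigma(e)=\sum_{e'\in E_r}a_\Sigma(e')$. Since $J(a)=0$, it follows that
\[\sum_\Sigma\chi(p_\Sigma)a_\Sigma(e)=\sum_{e'\in E_r}\sum_\Sigma\big(\chi(p_\Sigma)-\chi(b(x'))\big)\,a_\Sigma(e').\]
If $x'\in\Sigma$, then $b(x')-p_\Sigma=\pi(x')v$ with $v$ in a fixed finite set. By \eqref{eq:haa} and Cauchy--Schwarz, the right side is at most $C(r+1)$ times the norm of $a$ on $E_r$. This tends to zero, which proves the claim.

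Multiplication by $\chi(p_\Sigma)$ preserves exponential decay, so it can be repeated. The indicator function of one label is a bounded pointwise limit of products of such functions. As $\ker J$ is closed, it contains the restriction of $a$ to any one label. Some such restriction is nonzero.

\emph{Step 3.} After translating, the label is $p_i$, so $a$ is supported on the sheets indexed by $F_i/K_i$. The image of $K_i\backslash T_i$ in $F_i\backslash T$ is a finite graph. Its fundamental group $K'\le F_i$ contains $K_i$, necessarily as a free factor. On these sheets, $J$ is the natural map $H_1(K_i;\ell^2F_i)\to H_1(K';\ell^2F_i)$. A free factor induces an injection on homology with any coefficients. So $a=0$, a contradiction.
\end{proof}

\begin{coro}\label{cor:stab}
In a tempered affine action of $G$, the points with noncyclic stabilizer in $F$ form finitely many $F$-orbits, and their stabilizers in $G$ are subtori. In particular, every nonamenable point stabilizer is a subtorus.
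\end{coro}

\begin{proof}
By Theorem~\ref{C}, there are finitely many such orbits and the stabilizers in $F$ are finitely generated. The quotient $G/F$ permutes these orbits, so each such point is fixed by an element outside $F$. Finally, a nonamenable subgroup of $G$ meets $F$ in a noncyclic group.
\end{proof}

\subsection{Bounded walks}

\begin{prop}\label{prop:entropy}
Consider a tempered affine action of $G$. Let $(g_n)_{n\in\ZZ}$ be an ergodic stationary process with values in a finite subset of $G$, and put $x_n=g_1\cdots g_n$. Suppose that $\norm{b(x_n)}$ is uniformly bounded and that $\max_g\PP(x_n=g)$ decays exponentially. Then there are a nonamenable point stabilizer $G_0$ and a random coset $A$ of $G_0$, determined by $(g_n)_{n\le0}$, such that almost surely $x_n\in A$ for infinitely many $n>0$.
\end{prop}

\begin{proof}
We may assume that the Hilbert space $\VV$ is separable. Let $\tau$ be the shift, and define $x_n$ for $n\le0$ by the rule $x_{n+m}=x_n\,(x_m\circ\tau^n)$. Let $\nu_n$ be the law of $x_n$. By rapid decay, $\norm{\lambda(\nu_n)}$ decays exponentially.

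The map $f\mapsto x_1\cdot(f\circ\tau)$ is an affine isometry of $L^2(\PP;\VV)$. The orbit of $0$ is $(b(x_n))_{n\in\ZZ}$, which is bounded, so the isometry has a fixed point. By the mean ergodic theorem, the forward and the backward Ces\`aro averages of this orbit converge to the same fixed point $p$. Thus $p$ is a random point of $\VV$ with $p=x_n\cdot(p\circ\tau^n)$. It is a function of $(g_n)_{n\le0}$, and also a function of $(g_n)_{n\ge1}$. Let $\mu$ be its law. We claim that $\mu$ has an atom.

Let $h$ be the entropy of the process. The mutual information between $(g_1,\dots,g_n)$ and $(g_j)_{j\le0}$ equals $H(g_1,\dots,g_n)-nh=o(n)$. The same holds with $(g_j)_{j>n}$ in place of $(g_j)_{j\le0}$. So $x_n$ has mutual information $o(n)$ with each of $p$ and $p\circ\tau^n=x_n^{-1}p$. Writing $\mu_g$ for the law of $p$ given $x_n=g$, and $D$ for relative entropy, this says that
\[\sum_g\nu_n(g)\big(D(\mu_g\|\mu)+D(\mu_g\|g\mu)\big)=o(n).\]
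Let $\Aff(\mu,\mu')=\int\sqrt{d\mu\,d\mu'}$. Jensen's inequality for $\mu_g$ gives $\Aff(\mu,g\mu)^2\ge\exp(-D(\mu_g\|\mu)-D(\mu_g\|g\mu))$. A second application gives
\begin{equation}\label{eq:aff}
\sum_g\nu_n(g)\Aff(\mu,g\mu)^2\ge e^{-o(n)}.
\end{equation}

Suppose $\mu$ has no atom. Then $\mu\times\mu$ is absolutely continuous with respect to a quasi-invariant measure on the set of pairs $(p,p')$ with $p\ne p'$. Let $\kappa$ be the associated Koopman representation. The function $g\mapsto\Aff(\mu,g\mu)^2$ is the coefficient of a unit vector of $\kappa$. Multiplication by the equivariant unit vector field $(p-p')/\norm{p-p'}$ embeds $\kappa$ in $\kappa\otimes\pi$, so $\kappa$ is tempered. The left side of \eqref{eq:aff} is therefore at most $\norm{\lambda(\nu_n)}$, a contradiction.

Let $p_0$ be an atom and $G_0$ its stabilizer. By ergodicity, almost surely $p\circ\tau^n=p_0$ for infinitely many $n>0$. For these $n$, the element $x_n$ lies in the coset $A=\{g:gp_0=p\}$. Moreover, $\PP(x_n\in G_0)\ge\PP(p=p_0=p\circ\tau^n)$, and the Ces\`aro limit of the right side is $\mu(p_0)^2>0$. If $G_0$ were amenable, then $\ell^2(G/G_0)$ would be tempered and $\PP(x_n\in G_0)\le\norm{\lambda(\nu_n)}\to0$.
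\end{proof}

\section{Resistance actions}\label{sec:res}

In this section $G$ is nonamenable. A \emph{model} for $G$ is the universal cover $X$ of the mapping torus of a graph map representing $\phi$. It is a contractible $2$-complex, and we identify $G$ with an orbit of vertices. We identify $\ell^2$-chains with $\ell^2$-cochains by the inner product. A chain is \emph{rapidly decaying} if all its norms $\norm\cdot_k$ are finite, and $C^\infty_j$ is the space of such $j$-chains.

\subsection{Construction}

A \emph{vortex} is a finitely supported integral $2$-cochain that is not the coboundary of a finitely supported real cochain.

\begin{lem}\label{lem:vortex}
No vortex is the coboundary of an $\ell^2$-cochain. If an edge of a fiber lies on a line in that fiber, then the $2$-cell above it is a vortex.
\end{lem}

\begin{proof}
Suppose $d\omega=\beta$, with $\omega\in\ell^2$ and $\beta$ integral. Modulo $\ZZ$, the cochain $\omega$ is closed, so it is the coboundary of a function $u$ with values in $\RR/\ZZ$. The function $e^{2\pi iu}$ has finite energy. By (D), $u$ is congruent to a constant plus a real function $f\in\ell^2$. Then $\omega-df$ is integral and square-summable, hence finitely supported. Its coboundary is $\beta$, so $\beta$ is not a vortex.

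For the second claim, let $\ell_n$ be the line in the $n$th fiber with the same ends in $\partial F$ as the given line. The attaching map sends the chain $\ell_n$ to $\ell_{n+1}$. So $\sum_n\ell_n\times[n,n+1]$ is a locally finite $2$-cycle, and it has coefficient $\pm1$ on the given cell.
\end{proof}

Let $\mathcal B$ be a union of finitely many $G$-orbits of vortices. Let $O\subset\mathcal B$ contain each element independently with probability $\epsilon$; its elements are the \emph{holes}. Let $\Pi$ be the orthogonal projection to the random subspace
\[Z(O)=\{\omega\in\ell^2C^1:\ \omega\perp d\,\ell^2C^0,\ d\omega\in\overline{\operatorname{span}}\,O\}.\]
Its von Neumann dimension is $\sum_e\EE\norm{\Pi e}^2$, where $e$ runs over representatives of the orbits of edges. As $X$ is $\ell^2$-acyclic, $d\colon(d\,\ell^2C^0)^\perp\to\ell^2C^2$ is injective with dense image. Additivity of dimension gives
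\begin{equation}\label{eq:dim}
\dim Z(O)=\dim\overline{\operatorname{span}}\,O\le|G\backslash\mathcal B|\,\epsilon,
\end{equation}
with equality if $\mathcal B$ is one orbit of $2$-cells. The map $z\mapsto\Pi z$ is equivariant, with values in the space of square-integrable random $\ell^2$-cochains. That space is a multiple of the regular representation. By rapid decay, there is $k$ such that
\begin{equation}\label{eq:rd}
\EE\norm{\Pi z}^2\le C\epsilon\norm z_k^2\qquad\text{for }z\in C_1^\infty.
\end{equation}

Fix a nonprincipal ultrafilter once and for all, and choose a sequence $\epsilon_n\to0$. Let $\VV$ be the ultraproduct of the spaces of random cochains for $\epsilon=\epsilon_n$. It is a tempered representation $\pi$ of $G$. By \eqref{eq:rd}, the formula
\[b(z)=\big(\Pi z/\sqrt{\epsilon_n}\big)_n\]
defines a continuous equivariant linear map $b\colon C_1^\infty\to\VV$.

\begin{lem}\label{lem:closed}
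The map $b$ vanishes on $\partial C^\infty_2$.
\end{lem}

\begin{proof}
By continuity, it suffices to treat a single $2$-cell $\sigma$. We have
\[\norm{\Pi\partial\sigma}=\sup\{|d\omega(\sigma)|:\omega\in Z(O),\ \norm\omega\le1\}.\]
This vanishes unless $\sigma$ lies in the support of a hole, an event of probability at most $C\epsilon$. Let $\kappa_r$ be the supremum of $|d\omega(\sigma)|$ over those $\omega$ of norm at most $1$ whose coboundary agrees on $N_r(\sigma)$ with a multiple of one element of $\mathcal B$. Only finitely many elements of $\mathcal B$ are nonzero on $\sigma$. So $\kappa_r\to0$, since otherwise a weak limit would contradict Lemma~\ref{lem:vortex}. The probability that two holes meet $N_r(\sigma)$ is at most $C_r\epsilon^2$. Thus $\EE\norm{\Pi\partial\sigma}^2\le C\epsilon\kappa_r^2+C_r\epsilon^2$ for every $r$.
\end{proof}

For a vertex $x$, we can now define $b(x)=b([1,x])$, where $[1,x]$ is any edge path from $1$ to $x$. Then $g\cdot v=\pi(g)v+b(g)$ is a tempered affine action. We call it a \emph{resistance action}.

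\subsection{Fixed points}

Let $K$ be a nonamenable subtorus acting freely and cocompactly on a connected graph $Y$. For a vertex $y$, let $r_y$ be the sum over all $n$ of the expected $n$th step of the simple random walk from $y$. The norms of the terms decay exponentially, so $r_y$ is a rapidly decaying $1$-chain with $\partial r_y=-y$. Hence
\[z_{x,y}=[x,y]+r_y-r_x\]
is a rapidly decaying cycle. We map $Y$ equivariantly to the $1$-skeleton of $X$ and suppress this map from the notation.

\begin{lem}\label{lem:fixed}
Let $b'\colon C_1^\infty\to\VV$ be continuous, linear, $K$-equivariant and zero on boundaries. The affine action of $K$ defined by $b'$ has a fixed point if and only if $b'$ vanishes on all rapidly decaying cycles of $Y$.
\end{lem}

\begin{proof}
If $b'(z_{x,y})=0$ for all $x,y$, then $b'(y)+b'(r_y)$ does not depend on $y$, and it is a fixed point. Conversely, let $p$ be fixed. The function $y\mapsto b'(y)-p$ is equivariant for the linear action, and $b'(z)=\sum_y\partial z(y)\,(b'(y)-p)$ for finite chains $z$. By rapid decay, the identity extends to rapidly decaying chains.
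\end{proof}

\begin{coro}\label{cor:nontrivial}
A resistance action defined by one orbit of $2$-cells has no global fixed point.
\end{coro}

\begin{proof}
Equality in \eqref{eq:dim} gives an edge $e$ with $b(e)\ne0$. The Laplacian $\Delta$ on vertices has a spectral gap, so its Neumann series shows that $f=\Delta^{-1}\partial e$ is rapidly decaying. Then $z=e-df$ is a rapidly decaying cycle with $\Pi z=\Pi e$. Apply Lemma~\ref{lem:fixed} to the $1$-skeleton of $X$.
\end{proof}

\subsection{Naturality}

\begin{prop}\label{prop:natural}
Let $q\colon K\to S$ be a quasi-isometric embedding of nonamenable free-by-cyclic groups. Consider finitely many resistance actions of $S$ with the same sequence $(\epsilon_n)$, each defined by one orbit of $2$-cells in some model. Let $b$ be the orbit map of their direct sum. There is a resistance action of $K$ such that $b\circ q$ is bounded on every nonamenable subtorus of $K$ that has a fixed point.
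\end{prop}

\begin{proof}
First suppose there is one action, defined by an orbit $\mathcal B$ in a model $X_S$. Extend $q$ to an integral chain map $q_*$ from a model $X_K$, using paths and fillings of bounded size. It is bounded on $\ell^2$ and preserves rapid decay, uniformly in the base point.

The pullbacks $q^*\sigma$ of the cells $\sigma\in\mathcal B$ have uniformly bounded supports and coefficients. So they lie in finitely many $K$-orbits, and each nonzero one arises from at most $m$ cells, for some $m$. Let $\mathcal B'$ be the union of those orbits that consist of vortices. If $q^*\sigma$ is not a vortex, write $q^*\sigma=d\alpha_\sigma$, with $\alpha_\sigma$ of uniformly bounded size and supported uniformly close to $q^*\sigma$. Put $\alpha_\sigma=0$ for all other $2$-cells and whenever $q^*\sigma=0$. Define a bounded operator on $1$-cochains by
\[q^\sharp\omega=q^*\omega-\sum_\sigma d\omega(\sigma)\,\alpha_\sigma.\]
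Its adjoint $q_\sharp$ differs from $q_*$, on each rapidly decaying chain, by an element of $\partial C_2^\infty$.

Let $O\subset\mathcal B$ have density $\epsilon$. The vortices among the $q^*\sigma$ with $\sigma\in O$ occur independently, each with probability at most $m\epsilon$. So we can couple $O$ with a set of holes $O'\subset\mathcal B'$ of density $m\epsilon$ that contains them. If $\omega\in Z(O)$, then $dq^\sharp\omega\in\overline{\operatorname{span}}\,O'$. For a rapidly decaying cycle $z$ on $X_K$, we get
\[\langle\omega,q_\sharp z\rangle=\langle q^\sharp\omega,z\rangle=\langle q^\sharp\omega,\Pi'z\rangle,\]
and hence $\norm{\Pi q_\sharp z}\le C\norm{\Pi'z}$. Let $b'$ be the resistance action of $K$ defined by $\mathcal B'$ and $(m\epsilon_n)$. By Lemma~\ref{lem:closed}, $\norm{b(q_*z)}\le C\norm{b'(z)}$.

Suppose a nonamenable subtorus $K_1$ has a fixed point for $b'$. Apply Lemma~\ref{lem:fixed} to its Cayley graph. For $x,y\in K_1$ we get $b(q_*z_{x,y})=0$, that is,
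\[b(qy)-b(qx)=b(q_*r_x)-b(q_*r_y).\]
The right side is bounded by \eqref{eq:rd}. For several actions, use the union of the sets $\mathcal B'$ and the largest $m$.
\end{proof}

\section{Nested laminations are carried by point stabilizers}\label{sec:nested}

\begin{prop}\label{prop:nested}
Suppose that $G$ has no slender splitting and that $\Lambda'\subsetneq\Lambda$ are attracting laminations. In every resistance action of $G$, some subtorus carrying $\Lambda'$ has a fixed point.
\end{prop}

By (N2), some $H\in\mathcal M[\Lambda]$ carries a generic leaf $\ell'$ of $\Lambda'$, and $H$ does not carry $\Lambda$. The subgroup $H$ is nonamenable, malnormal and peripheral. In this section, ``coset'' means a left coset of $H$.

\subsection{Localizing at a coset}

Let $\iota\colon X_H\to X$ be an $H$-equivariant cellular map from a model for $H$. For $A=gH$, let $X_A$ be the smallest subcomplex containing $g\iota(X_H)$. Each edge lies in boundedly many $X_A$. Restrict the random cochains to $X_A$ by setting
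\[b_A(z)=\big(\mathbf 1_{X_A}\Pi z/\sqrt{\epsilon_n}\big)_n\in\VV.\]
Then
\begin{equation}\label{eq:bessel}
\sum_A\norm{b_A(z)}^2\le C\norm{b(z)}^2\qquad\text{and}\qquad b_{gA}(gz)=\pi(g)b_A(z).
\end{equation}
In particular $b_A$ vanishes on boundaries, and $b_H$ defines a tempered affine action of $H$.

\begin{lem}\label{lem:local}
A nonamenable subtorus of $H$ that has a fixed point for $b_H$ also has one for $b$.
\end{lem}

\begin{proof}
Only finitely many $H$-orbits of elements of $\mathcal B$ have nonzero pullback under $\iota$. Define a random projection $\Pi^H$ on $X_H$ as in \S\ref{sec:res}, using the pullbacks of the holes. The estimates \eqref{eq:dim} and \eqref{eq:rd} hold for it. Let $z'$ be a rapidly decaying cycle on $X_H$ and $z=\iota_*z'$. The coboundary of $\iota^*\Pi z$ lies in the closed span of the pulled back holes. Therefore
\[\EE\norm{\Pi z}^2=\EE\langle\iota^*\Pi z,z'\rangle=\EE\langle\iota^*\Pi z,\Pi^Hz'\rangle\le C\big(\EE\norm{\iota^*\Pi z}^2\big)^{1/2}\sqrt\epsilon\,\norm{z'}_k.\]
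Dividing by $\epsilon$ gives $\norm{b(z)}^2\le C\norm{b_H(z)}\norm{z'}_k$. Now apply Lemma~\ref{lem:fixed} to $b_H$ and then to $b$.
\end{proof}

For $x\in G$, put $u_A(x)=b_A([1,x])$. By \eqref{eq:bessel}, $u_A$ has finite energy on any set of edges that meets each orbit of the stabilizer of $A$ in boundedly many edges. In particular,
\begin{equation}\label{eq:energy}
u_A\text{ has finite energy on every set with bounded projection to }A.
\end{equation}
By (R2), this applies to each coset $B\ne A$. So by (D), applied to $H$, there is a vector $u_A(B)$ such that $u_A-u_A(B)$ is square-summable on $B$. Explicitly, $u_A(B)=u_A(x)+b_A(r_x)$ for $x\in B$, where $r_x$ is defined by the random walk on $B$. For $B,B'\ne A$, define the \emph{angle}
\[\angle_A(B,B')=\norm{u_A(B)-u_A(B')}.\]
Angles are $G$-invariant, and \eqref{eq:bessel} gives $\sum_A\angle_A(B,B')^2<\infty$.

\subsection{The cosets are arranged like a tree}

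\begin{lem}\label{lem:axiom}
If $A,A',B$ are distinct cosets, then $\angle_A(A',B)=0$ or $\angle_{A'}(A,B)=0$.
\end{lem}

\begin{proof}
Put $f=\norm{u_A-u_A(A')}$ and $f'=\norm{u_{A'}-u_{A'}(A)}$. If the lemma fails, then there is $\eta>0$ such that $\min(f,f')>2\eta$ at all but finitely many points of $B$. Some component $U$ of the set $\{\min(f,f')>\eta\}$ contains infinitely many of these points. We claim that $\pr_A(U)$ is bounded.

Suppose not. Then there are points $x_0\in U$ with $o=\pr_Ax_0$ arbitrarily far out in $A$. Follow a path $\gamma$ in $U$ from $x_0$ until its projection first reaches distance $D_0$ from $o$. By (R1), geodesics from $o$ to the vertices of $\gamma$ lie in $R_o=\pr_A^{-1}(N_D(o))$, with $D$ independent of $o$. By (R2), the sets $R_o$ for distant $o$ all lie in one set with bounded projection to $A'$. By \eqref{eq:energy}, the energy $\mathcal E_o$ of $f'$ on $R_o$ tends to zero as $o\to\infty$. So does $f'(o)$, since $f'$ is square-summable on $A$.

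By (R3), the function $w=\rho_o(x_0,\cdot)$ reaches the value $c$ along $\gamma$. Choose $s\in(0,c]$ uniformly at random. Let $x_s$ be the first vertex of $\gamma$ with $w(x_s)\ge s$, and join $o$ to $x_s$ by a geodesic. If this geodesic contains an edge $e$ at distance $k$ from $o$, then the values of $w$ on $e$ are within $C\theta^k$ of $s$. So the probability $P(e)$ that it contains $e$ is at most $C\theta^k$. The geodesic contains at most one edge at each distance from $o$, so $\sum_eP(e)^2\le C\sum_k\theta^k$. Cauchy--Schwarz now gives
\[\eta\le\EE f'(x_s)\le f'(o)+\sum_eP(e)\,|df'(e)|\le f'(o)+C\sqrt{\mathcal E_o}.\]
This fails for distant $o$, which proves the claim. By symmetry, $\pr_{A'}(U)$ is bounded too.

Consider the function equal to $\min(f,f')-\eta$ on $U$ and to zero elsewhere. It has finite energy by \eqref{eq:energy}. It exceeds $\eta$ at infinitely many points of $B$ and vanishes at all but finitely many points of $A$. This contradicts (D) for $G$.
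\end{proof}

\begin{lem}\label{lem:finite}
For all cosets $B,B'$, only finitely many $A$ satisfy $\angle_A(B,B')>0$.
\end{lem}

\begin{proof}
Let $\Sigma_\eta(B,B')$ be the finite set of cosets $A\ne B,B'$ with $\angle_A(B,B')\ge\eta$, and let $n_\eta(B,B')$ be its size. We first draw three consequences from Lemma~\ref{lem:axiom}.

First, for three given cosets, at most one function $u_A$ takes three distinct values on them. Indeed, if $u_A$ does and $A'\ne A$, then two of the three have nonzero angle with $A'$ at $A$. So $u_{A'}$ takes the value $u_{A'}(A)$ on both.

Second, let $\mathcal C$ be a finite set of cosets. Discard the $A$ that belong to $\mathcal C$ or take more than two values on it. Their number is bounded in terms of $|\mathcal C|$. Each remaining $u_A$ is constant on $\mathcal C$ or partitions it into two parts, and no two of these partitions cross.

Third, for distinct $A,A'\in\Sigma_\eta(B,B')$, the value $u_{A'}(A)$ is either $u_{A'}(B)$ or $u_{A'}(B')$, and $u_A(A')$ is correspondingly $u_A(B')$ or $u_A(B)$. Declaring $A<A'$ in the first case gives a total order on $\Sigma_\eta(B,B')$, natural under $G$.

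So the remaining cosets with angle at least $\eta$ are the edges of a finite tree to which $\mathcal C$ maps. The metric of this tree differs from $n_\eta$ by an amount bounded independently of $\eta$.

Suppose the lemma fails. Then $M_\eta=\max_sn_\eta(H,sH)$, taken over the generators $s$ of $G$, tends to infinity as $\eta\to0$. An ultralimit of $n_\eta/M_\eta$ is a nonzero invariant $0$-hyperbolic pseudometric on $G/H$. Thus $G$ acts on an $\RR$-tree spanned by the orbit of a point fixed by $H$, and this orbit is not a single point.

We claim that arc stabilizers are amenable. Let $g$ fix an arc $J$, which we may take to lie in a segment $[B,B']$. Let $I_\eta$ be the interval of $\Sigma_\eta(B,B')$ whose rescaled position is $J$; its size tends to infinity like $M_\eta$. Up to boundedly many elements, $I_\eta$ and $gI_\eta$ are segments in the finite tree for $\{B,B',gB,gB'\}$, and both converge to $J$ after rescaling. So $|gI_\eta\mathbin\triangle I_\eta|=o(|I_\eta|)$. The sets of ordered pairs of distinct elements of $I_\eta$ are therefore F\o lner sets for the stabilizer of $J$. By malnormality, $G$ acts freely on ordered pairs of distinct cosets. This proves the claim.

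Arc stabilizers are thus slender, and they satisfy the ascending chain condition, so the action is stable. It has no global fixed point, since $H$ fixes no arc. By \cite[Theorem~9.5]{BF}, $G$ splits over an amenable subgroup, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nested}]
For $x\in G\setminus H$, put $\bar u(x)=u_H(xH)$. This map is equivariant for the affine action of $H$ defined by $b_H$. Apply Lemma~\ref{lem:finite} to the pairs $(H,sH)$ with $s$ a generator, and translate. We find $r$ such that $\bar u$ is constant on each component of $G\setminus N_r(H)$.

Let $F_H$ be the fiber of $H$, and let $T'$ be an $F_H$-cocompact subtree of the Cayley tree that contains $\ell'$ and $F\cap N_r(H)$. Exhaust $\ell'$ by finite segments $I_j$. As $\Lambda'\subset\Lambda$, there is a generic leaf $\ell_j$ of $\Lambda$ containing $I_j$. Since $H$ does not carry $\Lambda$, the leaf $\ell_j$ leaves $T'$ in both directions. Let $x_j^\pm$ be its first vertices outside $T'$. By Lemma~\ref{lem:nocross}, $\bar u(x_j^-)=\bar u(x_j^+)$.

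After passing to a subsequence, $x_j^\pm=h_j^\pm y^\pm$ with $h_j^\pm\in F_H$ and $y^\pm$ independent of $j$. Each element $(h_j^-)^{-1}h_j^+$ takes $\bar u(y^+)$ to $\bar u(y^-)$. So these elements lie in a single right coset of the stabilizer $F_1$ of $\bar u(y^-)$ in $F_H$. By Theorem~\ref{C}, $F_1$ is finitely generated, and hence quasiconvex. The segments $(h_j^-)^{-1}I_j$ therefore lie in a fixed neighborhood of $F_1$. Translating by elements of $F_1$ and passing to a further subsequence, we see that $F_1$ carries a translate of $\ell'$.

In particular, $F_1$ is not cyclic. By Corollary~\ref{cor:stab}, the stabilizer of $\bar u(y^-)$ in $H$ is a subtorus. It carries $\Lambda'$, and it has a fixed point for $b$ by Lemma~\ref{lem:local}.
\end{proof}

\section{Maximal laminations are not}\label{sec:maximal}

Call a nonamenable free-by-cyclic group $G$ \emph{reduced} if it has no cyclic splitting and no splitting over tori relative to $\mathcal P(G)$. A reduced group is not polynomial.

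\begin{prop}\label{prop:maximal}
Let $G$ be reduced and $[\Lambda]$ a maximal orbit of attracting laminations. There is an orbit of $2$-cells in a model for $G$ such that, in the associated resistance actions, no point stabilizer carries a lamination in $[\Lambda]$.
\end{prop}

\begin{proof}
\emph{Step 1: the model.} Let $\mathcal F$ be a maximal $\phi$-invariant proper free factor system, possibly empty. By \cite[Lemma~4.1]{DGGMU} and its proof, there is a relative train track map $f\colon\Gamma\to\Gamma$ whose lower strata $\Gamma_0$ represent $\mathcal F$ and whose top stratum is exponentially growing. If $[\Lambda_1]$ is the top lamination orbit, then $\mathcal N[\Lambda_1]$ supports $\mathcal F$. We claim that $\mathcal F$ can be chosen so that $[\Lambda_1]=[\Lambda]$ and one of the following holds:
\begin{itemize}
\item[(a)] $\mathcal F=\mathcal N[\Lambda]$;
\item[(b)] $G$ has no slender splitting at all.
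\end{itemize}

If a proper free factor system supports $\mathcal N[\Lambda]$, then the smallest one is invariant, and we can choose $\mathcal F$ to support $\mathcal N[\Lambda]$. By (N2) and maximality, $[\Lambda_1]=[\Lambda]$ and (a) holds. Otherwise $F$ is one-ended relative to $\mathcal N[\Lambda]$. By the proof of \cite[Proposition~4.3]{DGGMU}, the canonical relative JSJ tree has a surface vertex on which a power of $\phi$ is pseudo-Anosov. The edges at such vertices have cyclic stabilizers. As $G$ is reduced, the tree must be a point. So $G$ is virtually the fundamental group of a finite volume hyperbolic $3$-manifold, $\Lambda$ is the only attracting lamination, and (b) holds for any choice of $\mathcal F$.

Let $X$ be the model defined by $f$, and let $\mathcal B$ be the orbit of a $2$-cell above an edge of the top stratum. This cell is a vortex by Lemma~\ref{lem:vortex}. The holes avoid the subcomplexes lying over $\Gamma_0$. Each $\omega\in Z(O)$ is therefore closed on the subcomplex belonging to a noncyclic member of $\mathcal F$. By (D) it is exact there, with a square-summable primitive, so it vanishes on the rapidly decaying cycles of that subcomplex. By Lemma~\ref{lem:fixed}, every noncyclic member of $\mathcal F$ has a fixed point.

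\emph{Step 2: colors.} Suppose that the stabilizer of a point $p$ carries a lamination in $[\Lambda]$. Then every generic leaf of $[\Lambda]$ is carried by the stabilizer of a point of $Gp$. This point is unique, since noncyclic subgroups of $F$ fix at most one point. Call it the \emph{color} of the leaf. Colors are $G$-equivariant.

Let $T$ be the tree obtained from the universal cover of $\Gamma$ by collapsing each component of the preimage of $\Gamma_0$. Its nontrivial vertex stabilizers $F_v$ represent $\mathcal F$. The map $f$ induces a $\Phi$-equivariant map $\bar f\colon T\to T$ that takes generic leaves of $[\Lambda]$ onto generic leaves, and every edge of $T$ lies on such a leaf. Let $(\ell,s,I)$ be a pinned leaf of $\Lambda$. If two generic leaves share an edge of $T$, then their images under a suitable high power of $t$ share a translate of $I$. Corollary~\ref{cor:stab} allows us to apply Lemma~\ref{lem:label} to $Gp$, so the two leaves have the same color. Hence each edge of $T$ has a color.

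Consider the maximal subtrees $Y\subset T$ whose edges all have one color, and let $F_Y$ be the stabilizer of $Y$ in $F$. The stabilizer of the color is finitely generated, and $Y$ is a component of an invariant subforest of its minimal subtree. So $F_Y$ is a free factor of that stabilizer. In particular, $F_Y$ is finitely generated and fixes the color. It acts cocompactly on $Y$ and carries the generic leaves in $Y$, so it is not cyclic.

The map $\bar f$ sends each $Y$ into some $Y'$, and $\Phi(F_Y)\le F_{Y'}$. Every generic leaf is the image of another, so $\bar f$ permutes the finitely many $F$-orbits of these subtrees. An automorphism of $F$ cannot map a finitely generated subgroup properly into itself \cite[Lemma~6.0.6]{BFH}. Therefore $\Phi(F_Y)=F_{Y'}$, and $Y\mapsto Y'$ is a bijection.

\emph{Step 3: a splitting.} Let $\mathcal T$ be the bipartite tree whose vertices are the subtrees $Y$ and the vertices $v$ of $T$, with an edge when $v\in Y$. Suppose an edge at $v$ has trivial stabilizer and $v$ does not have valence one. Then $F$ has a free splitting in which all $F_Y$ and $F_v$ are elliptic. The smallest free factor system supporting these subgroups is invariant and proper, and it is strictly larger than $\mathcal F$. This contradicts maximality. So the vertices with trivial stabilizer have valence one; delete them. The map $\bar f$ induces a bijection of the remaining vertices that preserves adjacency. Hence $G$ acts on the remaining tree.

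In case (a), every polynomial subtorus normalizes some $F_v$ by (N1), so it is elliptic. Now delete also the vertices of valence one with cyclic stabilizer. If some remaining edge has cyclic stabilizer in $F$, then each side of it contains a vertex with noncyclic stabilizer. Collapsing the other orbits of edges gives a splitting of $G$ over a torus, which is relative to $\mathcal P(G)$ in case (a). This is impossible in both cases.

So all remaining edge and vertex stabilizers in $F$ are noncyclic. Each vertex stabilizer has a fixed point in $\VV$, by Steps 1 and 2, and adjacent ones have the same fixed point. Thus there is only one color. It is fixed by $G$, contradicting Corollary~\ref{cor:nontrivial}.
\end{proof}

\section{Quasi-isometry invariance of depth}\label{sec:main}

Call a map $q\colon G'\to G$ of free-by-cyclic groups \emph{admissible} if it is a quasi-isometry, or if it is a quasi-isometric embedding and $G$ is hyperbolic. Admissibility is preserved by bounded perturbations, by translations, and by pointwise limits with fixed constants. The following reduction is proved in Appendix~\ref{app:sep}.

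\begin{prop}\label{prop:reduce}
Let $q\colon G'\to G$ be admissible, and let $K\le G'$ be a nonamenable subtorus with no slender splitting. If $q(K)$ is near a subtorus $S\le G$, then it is near a coset of a reduced subtorus of $S$.
\end{prop}

\begin{theo}\label{thm:main}
Let $q\colon G'\to G$ be admissible, and let $K\le G'$ and $S\le G$ be subtori. If $q(K)$ is near a coset of $S$, then $\delta(K)\le\delta(S)$.
\end{theo}

\begin{proof}
We prove by induction on $d\ge1$ that $\delta(K)\ge d$ implies $\delta(S)\ge d$. By Lemma~\ref{lem:height} and Proposition~\ref{prop:core}, we may assume that $K$ has no slender splitting. By Lemma~\ref{lem:height} and Proposition~\ref{prop:reduce}, we may assume that $S$ is reduced. After translating and perturbing $q$, we may assume that $q(K)\subset S$. As subtori are undistorted, $q\colon K\to S$ is a quasi-isometric embedding. Reduced groups are not polynomial, which settles the case $d=1$. Let $d\ge2$.

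For each maximal orbit $[\Lambda]$ of $S$, take a resistance action given by Proposition~\ref{prop:maximal}. Let $b$ be the orbit map of the direct sum. The group $K$ has a lamination of height $d-1$ that is properly contained in another. By Propositions~\ref{prop:natural} and~\ref{prop:nested}, there is a subtorus $K_1\le K$ such that $\delta(K_1)\ge d-1$ and $b\circ q$ is bounded on $K_1$.

\emph{Finding a subgroup.} The group $K_1$ acts on the right on maps $G'\to G$ by $(\xi\cdot k)(x)=\xi(k)^{-1}\xi(kx)$. Let $\Xi$ be the closure of $\{q\cdot k:k\in K_1\}$ under pointwise convergence. It is compact. Every $\xi\in\Xi$ is admissible, sends $1$ to $1$ and $K$ into $S$, and satisfies $\norm{b(\xi(k))}\le C$ for $k\in K_1$.

Choose an ergodic stationary measure on $\Xi$ for the simple random walk on $K_1$. Let $\xi_n=\xi_{n-1}\cdot s_n$, for $n\in\ZZ$, be the associated stationary Markov chain, and put $g_n=\xi_{n-1}(s_n)\in S$. Then $g_1\cdots g_n=\xi_0(s_1\cdots s_n)$. The group $K_1$ is nonamenable and the fibers of $\xi_0$ are uniformly finite. So the hypotheses of Proposition~\ref{prop:entropy} hold, and we obtain a nonamenable point stabilizer $S_0\le S$.

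The steps $s_1,s_2,\dots$ are independent of $\xi_0$ and of $(g_n)_{n\le0}$. Conditioning on the latter, we find $\xi\in\Xi$ and $g\in S$ such that the random walk on $K_1$ almost surely visits $\xi^{-1}(gS_0)$ infinitely often. This holds from every starting point, since every point is reached with positive probability.

By Corollary~\ref{cor:stab}, $S_0$ is a subtorus. By Proposition~\ref{prop:maximal}, it carries no maximal lamination of $S$. By (N3), for each maximal orbit $[\Lambda]$ it lies in some $H_\Lambda\in\mathcal M[\Lambda]$. Put $S_1=\bigcap_\Lambda H_\Lambda$. This is a subtorus, since it contains $S_0$ and its fiber is finitely generated by Howson's theorem. It carries no maximal lamination, so $\delta(S_1)<\delta(S)$ by Lemma~\ref{lem:height}.

\emph{The image of $K_1$ is near $gS_1$.} A set that is near each of finitely many cosets $gH_\Lambda$ is near their intersection. So fix $\Lambda$ and put $A=gH_\Lambda$. Let $k\in K_1$, $o=\pr_A\xi(k)$ and $D=d(\xi(k),A)$, with distances measured in $S$. Let $y_n$ be the image under $\xi$ of the random walk started at $k$.

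We have $d(o,y_n)\ge D-Cn$. The probability that $y_n$ equals a given point decays exponentially in $n$, and balls in $S$ grow at most exponentially. Hence $\EE\,\theta^{d(o,y_n)}\le C\theta_1^n$ for some $\theta_1<1$ independent of $k$. The expected $\rho_o$-length of the path $(y_n)$ is thus at most
\[C\sum_{n\ge0}\min\big(\theta^{D-Cn},\theta_1^n\big),\]
which tends to zero as $D\to\infty$. On the other hand, the path almost surely tends to infinity and visits $A$ infinitely often. So its $\rho_o$-length is at least $c$, by (R3). Therefore $D$ is bounded independently of $k$.

The induction hypothesis, applied to $\xi$, $K_1$ and $S_1$, now gives $\delta(S)>\delta(S_1)\ge d-1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Apply Theorem~\ref{thm:main} with $K=G'=M(\psi)$ and $S=G=M(\phi)$. For Theorem~\ref{A}, apply it also to a quasi-inverse.
\end{proof}

\appendix

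\section{Generic leaves and subgroups}\label{app:tt}

\begin{proof}[Proof of Lemma~\ref{lem:nocross}]
The group $W\cap F$ acts cocompactly on $F\cap N_r(W)$. So this set lies in a subtree $T'$ of the Cayley tree on which $W\cap F$ acts cocompactly. If $T'$ contained a ray of $\ell$, then by birecurrence $W\cap F$ would carry a translate of $\ell$. Thus $\ell\cap T'$ is a finite segment, which we may assume to be nonempty. Extend it by one edge of $\ell$ at each end to get a segment $I$. We must join the endpoints of $I$ outside $N_r(W)$.

Let $g\in F$ represent a legal loop crossing the stratum of $\ell$, as in the proof of \cite[Lemma~A.3]{DGGMU}. Every segment of $\ell$ lies in an iterate of an edge of that stratum \cite[Lemma~3.1.10]{BFH}. So, for some $k\geq 1$, the geodesic $[1,\Phi^{kn}(g)]$ in the Cayley tree contains exponentially many disjoint translates $yI$ with $y\in F$. The cosets $yW$ are distinct, since a geodesic meets $yT'$ in a single segment.

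The word $t^{kn}gt^{-kn}$ is a path from $1$ to $\Phi^{kn}(g)$ of length $O(n)$. It meets $N_r(yW)$ for only $O(n)$ cosets $yW$, so for large $n$ it avoids one of these neighborhoods. Together with the two pieces of $[1,\Phi^{kn}(g)]$ outside the interior of $yI$, it joins the endpoints of $yI$ outside $N_r(yW)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:label}]
Only one stabilizer carries $\ell$, and $s\ell=\ell$, so $sx=x$. Suppose $F_y$ carries a line $\ell_1\supset I$. The lines $s^n\ell_1$ converge to $\ell$, and they are carried by $F_{s^ny}$. Only finitely many points have a stabilizer whose minimal subtree passes through a given vertex of $\ell$. So $s^ny$ takes one value $y'$ infinitely often, and $F_{y'}$ carries $\ell$. Thus $y'=x$, and $y=x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
We first observe that, in a slender splitting of a nonamenable free-by-cyclic group, every generic leaf is carried by a vertex group. By Lemma~\ref{lem:nocross}, applied to the edge groups, the two ends of the leaf lie on the same side of every edge. In a cyclic splitting of a free group, a line with this property and with nonperiodic ends is carried by a vertex group.

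Let $(\ell,s,I)$ be a pinned leaf of the lamination. Among the finitely generated subgroups of $F$ that carry $\ell$ and are normalized by a positive power of $s$, choose $F_0$ of least rank. Replace $s$ by that power, and put $K_0=\langle F_0,s\rangle$. If $K_i$ has a slender splitting, let $K_{i+1}$ be the vertex group carrying $\ell$, and let $F_{i+1}\lneq F_i$ be its fiber. By Lemma~\ref{lem:label}, $s\in K_{i+1}$. By minimality, all $F_i$ have the same rank.

Suppose the process never stops. By Takahasi's theorem on descending chains of bounded rank \cite{Tak}, $F_\infty=\bigcap_iF_i$ is a free factor of $F_i$ for large $i$. It is a proper one, so it has smaller rank, and it is normalized by $s$. Let $g\in F_0$ satisfy $I\subset g\ell$. Lemma~\ref{lem:label} shows inductively that $g\in F_i$ for all $i$. The leaf $\ell$ is birecurrent in $F_0$ by Lemma~\ref{lem:height}, so the inverses of these elements accumulate at both ends of $\ell$. Hence $F_\infty$ carries $\ell$, contradicting the choice of $F_0$.
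\end{proof}

\section{Reduction along splittings}\label{app:sep}

Let $q$, $K$ and $S$ be as in Proposition~\ref{prop:reduce}. We may assume that $q(K)\subset S$. The group $K$ is finitely presented and one-ended. It is neither polynomial nor virtually a surface group.

\begin{lem}\label{lem:elliptic}
Given a cyclic splitting of $S$, or a splitting over tori relative to $\mathcal P(S)$, the set $q(K)$ is near a coset of a vertex group.
\end{lem}

\begin{proof}
Fix a vertex $v_0$ of the tree. An edge $e$ cuts $S$ into two \emph{sides}, according to the position of $xv_0$. Let $\partial e$ be the set of elements adjacent to the opposite side. These sets form a locally finite family, and $\partial e$ is at finite Hausdorff distance from the stabilizer of $e$. Call a side \emph{$R$-shallow} if its intersection with $q(K)$ lies in $N_R(\partial e)$.

It suffices to find $R$ such that every edge has an $R$-shallow side. Indeed, orient each edge away from such a side. No two edges point away from each other, since $q(K)$ has exponential growth and each $\partial e$ has polynomial growth. There is no infinite directed ray, by local finiteness. So all edges point toward one vertex, and $q(K)$ is near a coset of its stabilizer.

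\emph{Cyclic edge groups.} Let $\chi$ be the pullback, to the vertices of a model $X_K$, of the indicator function of one side of $e$. Let $h$ be the composition of $q$ with the projection $S\to\ZZ$, extended to edges by choosing an endpoint. The edge group does not lie in the fiber, so $h$ is a quasi-isometric embedding on the support of $d\chi$, with constants independent of $e$. Let $\alpha_j$ be the restriction of $d\chi$ to $\{h=j\}$, and put $\beta_j=d\sum_{i\le j}\alpha_i$. These integral cochains have uniformly bounded size, so they lie in finitely many $K$-orbits. As $\beta_j-\beta_{j-1}=d\alpha_j$, all $\beta_j$ represent one class in $H^2_c(X_K;\RR)$.

Suppose that this class is zero. Write $\beta_j=d\gamma_j$, with $\gamma_j$ of uniformly bounded size and supported uniformly close to $\beta_j$. The cocycles $\alpha_j-\gamma_j+\gamma_{j-1}$ can be taken to lie in finitely many orbits. Since $K$ is one-ended, each is the coboundary of a finitely supported function $\chi_j$, whose support is uniformly close to that of the cocycle. Summing over $j$, we see that $\chi-\sum_j\chi_j$ is constant. So one side is uniformly shallow.

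Suppose that the class is nonzero. Then every $\beta_j$ is nonzero, so a neighborhood $L$ of the support of $d\chi$ is a quasi-line. The same formula assigns a class to any function whose coboundary is supported near $L$, and it does so linearly. A function supported near $L$ gets the zero class, as one sees by truncating it at $\{h\le0\}$. Only finitely many components of $X_K\setminus L$ have an indicator function with nonzero class. Since $\chi$ and $1-\chi$ both have nonzero class, each side contains a component of $X_K\setminus L$ that is not near $L$. Papasoglu's theorem \cite{Pap} now says that $K$ splits over a two-ended subgroup, a contradiction.

\emph{Torus edge groups.} Here $G$ is not hyperbolic, so $q$ is a quasi-isometry. Neither $G'$ nor $G$ is polynomial \cite{Mut}. Polynomial groups are not relatively hyperbolic \cite{Hag}. So $q$ matches the peripheral cosets for $\mathcal P(G')$ with those for $\mathcal P(G)$, up to uniform Hausdorff distance \cite{BDM}.

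After translating, we may assume that $e$ is one of finitely many edges and that $q(1)$ is uniformly close to $\partial e$; if this cannot be arranged, then one side misses $q(K)$. Let $P\in\mathcal P(G)$ contain the stabilizer of $e$. The subtorus $P\cap S$ is polynomial, so it fixes a vertex $w$. Let $S^-$ be the side of $e$ containing $w$, and let $S^+$ be the other side. We claim that
\begin{equation}\label{eq:side}
\text{for every $r$, the set }S^+\cap N_r(P)\text{ is near }\partial e.
\end{equation}
Indeed, a point $x$ of this set is boundedly close to some $y\in P\cap S$. The segment $[w,xv_0]$ contains $e$, and its translate by $y^{-1}$ is one of finitely many segments. So $y$ lies in finitely many right cosets of the stabilizer of $e$.

Let $P'$ be the peripheral coset of $G'$ matched with $P$, and let $Q$ be its stabilizer in $K$. There are finitely many possibilities for $P'$, so the constants below are uniform. The intersection of $K$ with any neighborhood of $P'$ is near $Q$. Hence there is $r$ such that each component of $K\setminus N_r(Q)$ maps into a single side of $e$. These components form finitely many $Q$-orbits, so those that are near $Q$ are uniformly close to it. If $S^+$ is not uniformly shallow, then by \eqref{eq:side} some component $U$ maps into $S^+$ and is not near $Q$.

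The stabilizer $Q_U$ of $U$ in $Q$ acts cocompactly on the frontier of $U$. By \eqref{eq:side}, this frontier maps near $\partial e$, so it has polynomial growth. Thus $Q_U$ is slender. If $K\setminus U$ is not near the frontier, then $Q_U$ has codimension one in $K$. By the algebraic torus theorem \cite{DSw}, $K$ then has a slender splitting, or is virtually polycyclic, or has a Fuchsian quotient with virtually polycyclic kernel. None of these holds. So $K\setminus U$ is near the frontier of $U$, uniformly since there are finitely many orbits of components. Therefore $S^-$ is uniformly shallow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Among the subtori of $S$ having a coset near which $q(K)$ lies, choose $S'$ of least rank. It is nonamenable, since $K$ has exponential growth. By Lemma~\ref{lem:elliptic}, no such subtorus of least rank has a cyclic splitting.

Consider the splittings of $S'$ over slender subgroups of members of $\mathcal P(S')$, relative to $\mathcal P(S')$. Their edge groups are tori, and each is elliptic in all of these splittings. As $S'$ is finitely presented, there is a relative JSJ tree, which then dominates all of them \cite[Theorem~2.20]{GL17}. By Lemma~\ref{lem:elliptic}, $q(K)$ is near a coset of one of its vertex groups $S''$. This is again a subtorus of least rank, so it has no cyclic splitting.

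Suppose $S''$ had a splitting over tori relative to $\mathcal P(S'')$. The incident edge groups would be elliptic in it, and so would the members of $\mathcal P(S')$ contained in $S''$. We could then refine the JSJ tree to a splitting of the above kind in which $S''$ is not elliptic, contradicting domination. So $S''$ is reduced.
\end{proof}

\end{document}
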